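# High-girth near-Ramanujan graphs with lossless vertex expansion up to size $n^{1-\delta}$

Claude

*Autonomous unpublished manuscript*

## Abstract

Kahale showed that near-optimal spectral expansion guarantees vertex expansion $d/2$ and no more, and McKenzie and Mohanty showed that logarithmic girth does not remove this barrier. Girth does force small sets to expand losslessly, but that argument cannot reach sets larger than $\sqrt n$. We give explicit graphs that pass both barriers.

For every $\delta,\epsilon>0$ and every sufficiently large $d=q+1$, with $q$ an odd prime power, we construct in deterministic polynomial time $d$-regular graphs on $n$ vertices such that:

1. the girth is $\Omega(\log n)$, and every nontrivial eigenvalue has magnitude at most $2\sqrt{d-1}+\epsilon$;
2. every set of at most $n^{1-\delta}$ vertices has vertex expansion $(1-o_d(1))d$.

The main tool is a polynomial method that works at constant degree. It shows that a lossy set, unrolled into the Bruhat–Tits tree, spans an infinite-dimensional representation of the loop group of $\mathrm{SL}_2$.

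## 1 Introduction

Let $X$ be a $d$-regular graph on $n$ vertices, and let $\Gamma(S)$ be the set of vertices with a neighbor in $S$. The *vertex expansion* of $S$ is $|\Gamma(S)|/|S|$. We say that $S$ expands *losslessly* if this ratio is $(1-o_d(1))d$.

A random regular graph has two remarkable properties at once. Its small sets expand losslessly, and it is *near-Ramanujan*: its nontrivial eigenvalues have magnitude at most $2\sqrt{d-1}+\epsilon$. Each property now has an explicit construction [LPS88, Mor94, MOP20, HLMRZ25]. The lossless expanders of [HLMRZ25], however, are assembled from small gadgets of degree proportional to $d$, so they are far from Ramanujan.

Conversely, the spectrum does not imply losslessness. Kahale [Kah95] proved that small sets in Ramanujan graphs have expansion about $d/2$, and that this is tight for near-Ramanujan graphs. McKenzie and Mohanty [MM21] asked whether high girth helps, and built near-Ramanujan graphs of logarithmic girth containing a set of expansion $(d+1)/2$. Kamber and Kaufman [KK22] found sets of size $O(\sqrt n)$ and expansion $d/2$ in Morgenstern's Ramanujan graphs.

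On the positive side, [MM21] shows that a Ramanujan graph of girth $C\log_{d-1}n$ is lossless on sets of size up to about $n^{C/4}$. For the graphs of [LPS88] this is $n^{1/3}$. The Moore bound gives $C\le 2$, so no improvement in girth can take this argument past $\sqrt n$. This leaves the following question.

> *Is there an explicit near-Ramanujan graph in which sets much larger than $\sqrt n$ expand by more than $d/2$?*

We show that there is, for sets of nearly linear size and with lossless expansion.

**Theorem 1.1.** *For every $\delta\in(0,1)$ there is $d_0$ with the following property. Let $d=q+1\ge d_0$, where $q$ is an odd prime power, and let $\epsilon>0$. For infinitely many $n$, a deterministic $\mathrm{poly}(n)$-time algorithm outputs a $d$-regular graph $X$ on $n$ vertices such that:*

1. $\max\{\lambda_2(X),-\lambda_n(X)\}\le 2\sqrt{d-1}+\epsilon$;
2. *the girth of $X$ is at least $\frac{\delta}{16}\log_{d-1}n$;*
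3. *every set $S$ with $|S|\le n^{1-\delta}$ satisfies $|\Gamma(S)|\ge\big(d-\lceil d^{1-\delta/8}\rceil\big)|S|$.*

The theorem stops short of linear size: for larger sets we know only Kahale's bound. It also does not decide whether the graphs of [LPS88] are themselves lossless.

### 1.1 Technical overview

**The construction.** Take a small $d$-regular Ramanujan graph $Z$ and a prime $p$ slightly larger than $d$. Label the edges of $Z$ with generators of a large $(p+1)$-regular Morgenstern graph, and let $X$ be the resulting lift. We analyze random labels and then derandomize.

**Vertex expansion.** A lossy set contains a subset in which every vertex shares many of its neighbors with other vertices of the subset. Reading labels along walks unrolls this subset into the Bruhat–Tits tree. We view the two types of tree vertices as points and lines in a projective space, so that each line of the unrolled set meets many others.

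Suppose a form of degree $\Delta$ vanishes at all the meeting points, and consider a point where its order of vanishing is smallest. The two lines through that point force the leading term to be killed by two derivatives. Three derivatives would give a contradiction. The third is unavailable when the direction of the second line varies algebraically along the first, and random labels rule this out.

Hence the meeting points impose every possible condition on forms of degree $\Delta$. Finally, we exhibit $n^{1-O(\delta)}$ independent forms that descend to the finite graph. So the lossy set must be large.

**Spectral expansion.** The average of the Morgenstern generators has norm below $1/\sqrt{d-1}$ on functions of mean zero. This is exactly what the nonbacktracking trace method needs.

### 1.2 Related work

**Expansion from girth.** Chen [Che24] sharpened the implication from girth to lossless expansion and removed its spectral hypothesis; see also [HMMP24]. The largest girth constant we know of is $C=8/5$, reported in [KR26] and attributed there to Double Agent. It corresponds to sets of size $n^{2/5}$.

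**Certification.** Kunisky and Yu [KY24] give evidence that expansion beyond $d/2$ cannot be certified efficiently in random regular graphs. Our algorithm checks only the spectrum and a condition on short walks in $Z$. Losslessness then follows from the algebraic structure.

**The polynomial method.** Guruswami, Umans and Vadhan [GUV09] and Kalev and Ta-Shma [KT22] used polynomials to construct lossless expanders of polylogarithmic degree. The idea that two curves through a point force a derivative to vanish is closest to [KT22] and to the proofs of the joints theorem [GK10, KSS10]. Our use of orders of vanishing follows the method of multiplicities [DKSS13].

The forms we use are generalized theta functions in the sense of [BL94]. We count them through initial terms of Hankel minors, as in [Con98].

**Lifts.** The spectral analysis adapts the walk encodings of [Bor20, MOP20, MM21]. Derandomizing lifts by conditional expectations goes back to [BL06]. The treatment of exceptional vertices follows the idea of Beck [Bec91].

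## 2 Preliminaries

### 2.1 Morgenstern's graphs

Write $\lambda(X)=\max\{\lambda_2(X),-\lambda_n(X)\}$. For an odd prime power $q$, let $\Sigma=\{\zeta\in\mathbb F_{q^2}:\zeta^{q+1}=-1\}$, and set
$$g_\zeta=\begin{pmatrix}t&\zeta(t-1)\\ \zeta^{-1}t&t\end{pmatrix}\qquad(\zeta\in\Sigma).$$
Then $|\Sigma|=q+1$, $\det g_\zeta=t$ and $g_\zeta g_{-\zeta}=tI$.

**Theorem 2.1** ([Mor94, Theorem 4.13]). *Let $\theta$ be a square in $\mathbb F_{q^{2r}}$ that generates this field over $\mathbb F_q$. The images of the matrices $g_\zeta(\theta)$ in $\mathrm{PGL}_2$ generate $\mathcal G=\mathrm{PSL}_2(\mathbb F_{q^{2r}})$. The Cayley graph is $(q+1)$-regular, has $\lambda\le2\sqrt q$, and has girth at least $\frac23\log_q|\mathcal G|$.*

Our matrices are Morgenstern's, transposed and multiplied by $t$, after the substitution $x=1/t$. A suitable $\theta$ exists for every $r\ge2$ and can be found by exhaustive search.

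### 2.2 Points and lines

Let $p$ be an odd prime. Put $\Bbbk=\overline{\mathbb F}_p$, $\mathbb K=\Bbbk((1/t))$, $\mathcal O=\Bbbk[[1/t]]$ and $\Lambda_0=\mathcal Oe_1\oplus\mathcal Oe_2$. The *index* of an $\mathcal O$-lattice $\Lambda\subset\mathbb K^2$ is
$$\dim\Lambda/(\Lambda\cap\Lambda_0)-\dim\Lambda_0/(\Lambda\cap\Lambda_0).$$

A *point* is a lattice of index $0$, and a *line* is a lattice of index $1$. A point *lies on* a line if it is contained in it. The incidence graph is the Bruhat–Tits tree, and $\mathrm{SL}_2(\mathbb K)$ acts transitively on incident pairs [Ser80].

Let $L_i=\Lambda_0+\Bbbk\,te_i$ for $i=1,2$. We use two copies of $\mathrm{SL}_2(\Bbbk)$: the group $G_0$ of constant matrices, and the group $G_1$ of matrices that are constant in the basis $te_1,e_2$. Put
$$u(b)=\begin{pmatrix}1&bt\\0&1\end{pmatrix}\in G_1,\qquad u^-(b)=\begin{pmatrix}1&0\\ b/t&1\end{pmatrix}\in G_1,\qquad n(c)=\begin{pmatrix}1&c\\0&1\end{pmatrix}\in G_0 .$$

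The points on $L_1$ are the lattices $g\Lambda_0$ with $g\in G_1$, and they correspond bijectively to the directions $\Bbbk\,ge_2$. All but one of them have the form $u(b)\Lambda_0$. The lines through $\Lambda_0$ other than $L_1$ are the lattices $n(c)L_2$.

**Definition 2.2.** A *turn* from a line $L$ is a pair $(P,L')$, where $L'\ne L$ is a line and the point $P$ lies on both. A *chart* for $L$ is an element $g\in\mathrm{SL}_2(\mathbb K)$ with $gL_1=L$. In this chart, the turn $\big(gu(b)\Lambda_0,\ gu(b)n(c)L_2\big)$ has *coordinates* $(b,c)$.

### 2.3 Semi-infinite wedges

We recall a standard construction [PS86, KR87]. It uses only multilinear algebra and is valid over any field. Let
$$\mathcal F=\bigcup_N\ \textstyle\bigwedge^{2N}\big(t^N\Lambda_0/t^{-N}\Lambda_0\big).$$
The space $\mathcal F$ has a basis of wedges of monomials $t^je_i$. Each basis wedge arises from the *vacuum*, the wedge of all monomials with $j\le0$, by removing finitely many monomials and adding equally many.

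The *degree* of a basis wedge is the sum of the exponents added minus the sum of the exponents removed. It is nonnegative, and zero only for the vacuum. The *weight* is the net number of $e_2$-monomials added minus the net number of $e_1$-monomials added.

**Fact 2.3.** Every point $\Lambda$ has a Plücker vector $[\Lambda]\in\mathcal F$, defined up to a scalar, and $[\Lambda_0]$ is the vacuum. The group $\mathrm{SL}_2(\mathbb K)$ acts projectively on $\mathcal F$, with $g[\Lambda]$ proportional to $[g\Lambda]$. The stabilizer $\mathrm{SL}_2(\mathcal O)$ of $\Lambda_0$ does not raise degrees.

The groups $G_0$ and $G_1$ each preserve a splitting of the monomials into pairs. So each acts linearly and rationally on $\mathcal F$, factor by factor.

**Fact 2.4.** The group $G_0$ preserves degree. The operator $n(c)-1$ lowers weight, and the Weyl element of $G_0$ negates weight and exchanges $L_1$ with $L_2$.

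In $G_1$, the coefficient of $b^i$ in $u(b)$ shifts (degree, weight) by $(i,-2i)$, and the coefficient of $b^i$ in $u^-(b)$ shifts it by $(-i,2i)$. The element $\operatorname{diag}(a^{-1},a)\in G_1$ acts on weight $\omega$ by $a^{\omega+1}$.

The extra $1$ appears because the vacuum contains $e_2$ but not its partner $te_1$.

**Fact 2.5.** The Lie algebra $\mathfrak h=t\,\mathfrak{sl}_2(\Bbbk[t])$ acts on $\mathcal F$ by the Leibniz rule, compatibly with conjugation by $G_0$ and by $u(b)$. The elements
$$x=tE_{12},\qquad y=tE_{21},\qquad z=t(E_{11}-E_{22})$$
raise degree by $1$ and shift weight by $-2$, $2$ and $0$ respectively. Moreover $\frac{d}{db}u(b)=u(b)x$ and $n(c)\,y\,n(-c)=y+cz-c^2x$.

## 3 Subtrees that span

Fix an integer $1\le\Delta<p$ and put $D=2\Delta+4$. Let $V\subset\mathcal F^{\otimes\Delta}$ be the span of the vectors $[\Lambda]^{\otimes\Delta}$ over all points $\Lambda$, and let $v=[\Lambda_0]^{\otimes\Delta}$.

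**Definition 3.1.** A subset of $\Bbbk^2$ is *generic* if no nonzero polynomial $A(b)+cB(b)$ with $\deg A,\deg B\le D$ vanishes on it. A set $\mathcal P$ of points and a nonempty set $\mathcal L$ of lines form a *rich family* if:

- every point of $\mathcal P$ lies on at least two lines of $\mathcal L$;
- every $L\in\mathcal L$ has a chart in which the coordinates of the turns $(P,L')\in\mathcal P\times\mathcal L$ from $L$ form a generic set.

A generic set has more than $D$ distinct first coordinates. So every line of a rich family contains at least $D+1$ points of $\mathcal P$. The main result of this section is the following.

**Theorem 3.2.** *If $(\mathcal P,\mathcal L)$ is a rich family, then the vectors $[\Lambda]^{\otimes\Delta}$ with $\Lambda\in\mathcal P$ span $V$.*

The space $V$ is stable under $\mathrm{SL}_2(\mathbb K)$ and under the substitutions $t\mapsto at$. It is therefore the direct sum of its pieces $V_{M,\omega}$ of degree $M$ and weight $\omega$. Put $V_M=\bigoplus_\omega V_{M,\omega}$, so that $V_0=\Bbbk v$.

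The space $V$ is also stable under $x$, which is a coefficient of $u(b)$, and hence under $y$ and $z$. These three elements generate $\mathfrak h$, because $\mathfrak{sl}_2$ is perfect in odd characteristic.

For a nonzero $\phi\in V^*$, the *order* of $\phi$ at the point $g\Lambda_0$ is the least $M$ such that $\phi\circ g$ is nonzero on $V_M$. By Fact 2.3 this does not depend on the choice of $g$. The order at $\Lambda$ is positive exactly when $\phi([\Lambda]^{\otimes\Delta})=0$.

**Lemma 3.3.** *Let $\chi\in V^*$ satisfy $\chi(v)=0$ and $\chi x=\chi y=\chi z=0$. Then $\chi=0$.*

*Proof.* Let $H$ be the group of operators generated by the $G_0$-conjugates of the $u(b)$. We first show that $Hv$ spans $V$.

Let $V^{(j)}$ be the span of the vectors $[\Lambda]^{\otimes\Delta}$ for points within tree distance $2j$ of $\Lambda_0$. Then $V^{(j+1)}$ lies in the span of $G_0G_1V^{(j)}$. The space $V^{(j)}$ is stable under $G_0$, and under the stabilizer $B_1$ of $\Lambda_0$ in $G_1$. Since $\bigcup_b u(b)B_1$ is Zariski dense in $G_1$, the span of $G_1V^{(j)}$ equals that of $\bigcup_bu(b)V^{(j)}$. Hence $V^{(j+1)}$ lies in the span of $HV^{(j)}$, and the claim follows by induction.

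Next, $\chi\xi=0$ for all $\xi\in\mathfrak h$, since $x,y,z$ generate $\mathfrak h$. Fix $g\in H$ and $g_0\in G_0$, and put $g(b)=g\,g_0u(b)g_0^{-1}$.

The vector $u(b)[\Lambda_0]$ has degree one in $b$, so $\chi(g(b)v)$ is a polynomial of degree at most $\Delta<p$. Its derivative at $b$ is $\chi(\xi\, g(b)v)$, where $\xi\in\mathfrak h$ is a conjugate of $x$. The derivative therefore vanishes, and the polynomial is constant. It follows that $\chi$ is constant on $Hv$, with value $\chi(v)=0$. ∎

The next lemma records what a single line tells us.

**Lemma 3.4.** *Suppose $\phi$ has order at least $M$ at $D+1$ points of $L_1$, and let $\omega\le\Delta+2$.*

*(a) For $w\in V_{M,\omega}$, the function $g\mapsto\phi(gw)$ on $G_1$ is a binary form of degree $\omega+\Delta$ in $ge_2$. In particular, it vanishes if $\omega<-\Delta$.*

*(b) For $w\in V_{M-1,\omega+2}$ and $g\in G_1$, we have $\phi(gxw)=0$.*

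*Proof.* Let $j\ge0$ be the largest integer such that $\phi(gw)\neq0$ for some $g\in G_1$ and some $w\in V_{M-j,\omega+2j}$. If there is no such $j$, then (a) is trivial and (b) follows as in the last paragraph below.

For $w\in V_{M-j,\omega+2j}$, put $F(g)=\phi(gw)$. By Fact 2.4 and the maximality of $j$, we have $F(gu^-(b))=F(g)$. So $F$ is a polynomial in the vector $ge_2$. The action of the diagonal matrices shows that it is homogeneous of degree $\omega+2j+\Delta$.

Choose $w$ with $F\ne0$, and let $g\Lambda_0$ be one of the $D+1$ given points. The coefficient of $b^i$ in $u(b)w$ has degree $M-j+i$, so $F(gu(b))$ is divisible by $b^j$. Thus the form $F$ has $D+1$ distinct zeros of multiplicity at least $j$, and
$$(D+1)j\le\omega+2j+\Delta\le D-2+2j.$$
This forces $j=0$, which proves (a).

It also shows that $\phi(gu(b)w)=0$ for all $w\in V_{M-1,\omega+2}$. Taking the coefficient of $b$ gives (b). ∎

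A second line confines the weights to the range where Lemma 3.4 applies.

**Lemma 3.5.** *Suppose $\phi$ has order at least $M$ at $D+1$ points of each of the lines $L_1$ and $n(c)L_2$. Then $\phi x$ and $\phi(y+cz)$ vanish on $V_{M-1}$. If $\phi$ is nonzero on $V_M$, then it is nonzero on some $V_{M,\omega}$ with $\omega\le\Delta$.*

*Proof.* First let $c=0$. By Lemma 3.4(a), $\phi$ vanishes on $V_{M,\omega}$ for $\omega<-\Delta$. Composing $\phi$ with the Weyl element of $G_0$ gives the same for $\omega>\Delta$.

Lemma 3.4(b) now shows that $\phi x$ vanishes on all of $V_{M-1}$. By the same symmetry, so does $\phi y$.

For general $c$, apply this case to $\phi\circ n(c)$. The element $n(c)$ commutes with $x$, conjugates $y$ to $y+cz-c^2x$, and preserves $\bigoplus_{\omega\le\Delta}V_{M,\omega}$. ∎

*Proof of Theorem 3.2.* Suppose a nonzero $\phi\in V^*$ kills $[\Lambda]^{\otimes\Delta}$ for every $\Lambda\in\mathcal P$. Let $M\ge1$ be the least order of $\phi$ at a point of $\mathcal P$, attained at $P$. After translating by a chart, we may assume that $P$ lies on $L_1\in\mathcal L$ and that the turns from $L_1$ are generic in the identity chart.

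Write $P=g_1\Lambda_0$ with $g_1\in G_1$. Since $P$ lies on a second line of $\mathcal L$, Lemma 3.5 shows that $\phi\circ g_1$ is nonzero on some $V_{M,\omega}$ with $\omega\le\Delta$. By Lemma 3.4(a), $\phi\circ u(b)$ is then not identically zero on that space.

Let $\omega_0$ be the least weight such that $\phi\circ u(b)$ is not identically zero on $V_{M,\omega_0}$. Then $-\Delta\le\omega_0\le\Delta$.

Take $w\in V_{M-1,\omega}$ with $\omega\in\{\omega_0-2,\omega_0\}$, and put
$$A(b)=\phi\big(u(b)\,yw\big),\qquad B(b)=\phi\big(u(b)\,zw\big).$$
By Lemma 3.4(a), both polynomials have degree at most $2\Delta+2$. If $(b,c)$ are the coordinates of a turn in $\mathcal P\times\mathcal L$, then Lemma 3.5 applied to $\phi\circ u(b)$ gives
$$A(b)+cB(b)=0 .$$
These coordinates form a generic set, so $A=B=0$. In addition, Lemma 3.4(b) gives $\phi(u(b)\,xw)=0$ for all $w\in V_{M-1,\omega_0+2}$.

Choose $b$ such that $\phi\circ u(b)$ is nonzero on $V_{M,\omega_0}$. Let $\chi$ equal $\phi\circ u(b)$ on this piece and zero on all other pieces. We have shown that $\chi x=\chi y=\chi z=0$, and $\chi(v)=0$ because $M\ge1$. This contradicts Lemma 3.3. ∎

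## 4 Rich families in congruence quotients

Apply Theorem 2.1 with $q=p$. Let $f\in\mathbb F_p[t]$ be the minimal polynomial of $\theta$, which has degree $2r$. For a word $w=\zeta_1\cdots\zeta_j$ over $\Sigma$, put
$$g_w=t^{-\lfloor j/2\rfloor}g_{\zeta_1}\cdots g_{\zeta_j},\qquad \Lambda_w=g_w\Lambda_0,$$
and let $\bar w$ be the image of $w$ in $\mathcal G$.

A direct computation gives $g_\zeta\Lambda_0=\Lambda_0+\Bbbk\,t(\zeta e_1+e_2)$. Hence $\Lambda_w$ is a point if $j$ is even and a line if $j$ is odd. The lattices $\Lambda_{w\zeta}$ are $p+1$ distinct neighbors of $\Lambda_w$ in the tree, and $\Lambda_{w\zeta(-\zeta)}=\Lambda_w$.

**Theorem 4.1.** *Let $\Delta=6h<p$, with $h\ge1$. Let $\mathcal W$ be a set of even words such that $\{\Lambda_w:w\in\mathcal W\}$ is the point set of a rich family. Then the words in $\mathcal W$ have at least $(h+1)^{6r-3}$ distinct images in $\mathcal G$.*

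We begin with a linear map that detects only the image in $\mathcal G$. Let $W=t^{1-r}\Bbbk[t]^2$. Call a point $\Lambda$ *regular* if $\Lambda+W=\mathbb K^2$ and $\Lambda\cap fW=0$. In that case let $\Pi(\Lambda)$ be the image of $\Lambda\cap W$ in $W/fW$. It has dimension $2r$.

**Lemma 4.2.** *There is a linear map $\Theta:\mathcal F\to\bigwedge^{2r}(W/fW)$ that sends $[\Lambda]$ to a Plücker vector of $\Pi(\Lambda)$ if $\Lambda$ is regular, and to $0$ otherwise. If $w,w'$ are even words with $\bar w=\bar w'$, then $\Theta[\Lambda_w]$ and $\Theta[\Lambda_{w'}]$ span the same subspace.*

*Proof.* Replace the monomials $t^je_i$ with $j>r$ by the basis $ft^{j-2r}e_i$ of $fW$. This is a unitriangular change of basis. Define $\Theta$ by retaining the coefficients of those wedges that contain every monomial with $j\le-r$ and no basis vector of $fW$.

The vector $\Theta[\Lambda]$ is nonzero exactly when $\Lambda$ surjects onto $\mathbb K^2/W$ and the kernel $\Lambda\cap W$ injects into $W/fW$. It then equals the wedge of a basis of $\Pi(\Lambda)$, up to a scalar.

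For the second statement, let a bar on a polynomial denote conjugation of its coefficients in $\mathbb F_{p^2}$. The matrices
$$\begin{pmatrix}\alpha&\beta(t-1)\\-\bar\beta t&\bar\alpha\end{pmatrix},\qquad\alpha,\beta\in\mathbb F_{p^2}[t],$$
form a ring, and this ring contains every $t^{-1}g_\zeta g_{\zeta'}$. So $g=g_{w'}g_w^{-1}$ has this form and has determinant $1$.

Since $\bar w=\bar w'$, we have $g(\theta)=\pm I$. Then $\alpha\mp1$, $\beta$ and their conjugates all vanish at $\theta$, so $g\equiv\pm I\pmod f$. Thus $g$ preserves $W$ and $fW$ and acts on $W/fW$ by a scalar. It therefore preserves regularity and does not change $\Pi$. ∎

**Lemma 4.3.** *If $\Delta=6h$, then $\dim\Theta^{\otimes\Delta}(V)\ge(h+1)^{6r-3}$.*

*Proof.* Identify $W/fW$ with $(\Bbbk[t]/f)^2$, so that $\Pi(\Lambda_0)$ has the basis $t^je_b$ with $0\le j<r$ and $b\in\{1,2\}$. Choose nilpotent matrices $N_1,N_2,N_3$ that span $\mathfrak{sl}_2(\Bbbk)$. For polynomials $Y_1,Y_2,Y_3$ of degree less than $2r$, put
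$$g=\prod_{\nu=1}^3(I+Y_\nu N_\nu)\in\mathrm{SL}_2(\Bbbk[t]).$$
The point $g\Lambda_0$ is regular, and $\Pi(g\Lambda_0)$ has the basis $g\,t^je_b$. We regard its Plücker coordinates as polynomials in the coefficients of the $Y_\nu$. It suffices to find $(h+1)^{6r-3}$ linearly independent products of $\Delta$ linear forms in these coordinates.

The linear term of $g$ is an arbitrary traceless matrix $Y=\sum_\nu Y_\nu N_\nu$. Let $\tau(\alpha)$ be the coefficient of $t^{2r-1}$ in $\alpha\bmod f$, and put $\xi^{ab}_s=\tau(t^sY_{ab})$. For $ab\in\{11,12,21\}$ and $0\le s\le2r-2$, these are $6r-3$ independent linear forms.

*One minor.* Fix $ab$ and indices $s_1<\dots<s_l$ of equal parity in $[0,2r-2]$. Put $i_\nu=\lfloor s_\nu/2\rfloor$ and $j_\nu=\lceil s_\nu/2\rceil$. Both sequences are strictly increasing and lie in $[0,r-1]$.

Start with the $2r$ coordinate functionals of the monomials of degree less than $r$. Replace the functional belonging to $t^{j_\nu}e_b$ by $(\alpha_1,\alpha_2)\mapsto\tau(t^{i_\nu}\alpha_a)$, for each $\nu$. The new functionals vanish on $\Pi(\Lambda_0)$.

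Evaluate the resulting $2r$ functionals on the basis of $\Pi(g\Lambda_0)$ and take the determinant. This is a linear form in the Plücker coordinates. Its part of lowest total degree is the Hankel minor
$$\pm\det\big(\xi^{ab}_{i_\nu+j_{\nu'}}\big)_{\nu,\nu'\le l}.$$
Give $\xi^{ab}_s$ the weight $s^2$. By the rearrangement inequality, the unique heaviest term of this minor is $\pm\prod_\nu\xi^{ab}_{s_\nu}$. We call it the *initial monomial*. For $l=0$ the initial monomial is $1$.

*Products of minors.* Initial monomials multiply under products. A monomial in the $6r-3$ variables with all exponents at most $h$ is a product of $6h$ monomials of the above kind, namely $h$ for each choice of $ab$ and of parity. So each of these $(h+1)^{6r-3}$ monomials is initial in a product of $\Delta$ linear forms in the Plücker coordinates. Polynomials with distinct initial monomials are linearly independent. ∎

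*Proof of Theorem 4.1.* By Theorem 3.2, the vectors $(\Theta[\Lambda_w])^{\otimes\Delta}$ with $w\in\mathcal W$ span $\Theta^{\otimes\Delta}(V)$. By Lemma 4.2, words with the same image contribute at most one dimension. Now apply Lemma 4.3. ∎

## 5 High-girth near-Ramanujan graphs with lossless vertex expansion

### 5.1 The construction

Put
$$\eta=\delta/8,\qquad K=\lceil d^{1-\eta}\rceil,\qquad h=\lfloor d^{1-3\eta}\rfloor,\qquad \Delta=6h,\qquad D=2\Delta+4,$$
and choose a prime $p\in[d^{1+2\eta},2d^{1+2\eta}]$. We take $d$ large in terms of $\delta$, so that $D\le d$ and $4d\le p\le d^{1+3\eta}$. From now on $d$, $\delta$ and $\epsilon$ are fixed, implied constants may depend on them, and $r\to\infty$.

Let $\Sigma$ and $\mathcal G$ be as in Section 4. By Theorem 2.1 with $q=d-1$, there is a $d$-regular graph $Z$ on $m$ vertices with
$$\Omega(|\mathcal G|^\eta)\le m\le|\mathcal G|^\eta,\qquad\lambda(Z)\le2\sqrt{d-1},\qquad g(Z)\ge\tfrac23\log_{d-1}m,$$
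where $g(Z)$ denotes the girth.

A *labeling* assigns $\zeta(a,a')\in\Sigma$ to each directed edge of $Z$, with $\zeta(a',a)=-\zeta(a,a')$. It defines a graph $X$ on the $n=m|\mathcal G|$ vertices $V(Z)\times\mathcal G$, with edges
$$(a,\gamma)\sim\big(a',\ \gamma\,\overline{\zeta(a,a')}\big).$$
A *random labeling* is uniform and independent on the undirected edges.

Since $X$ covers $Z$, it is $d$-regular and has girth at least $g(Z)$. For large $n$ this is at least $\frac\eta2\log_{d-1}n$, which proves part 2 of Theorem 1.1.

### 5.2 Vertex expansion

Fix $\zeta_0\in\Sigma$, and fix a chart for the line $\Lambda_{\zeta_0}$ in which all $p+1$ points $\Lambda_{\zeta_0\zeta}$ have a coordinate. Such a chart exists because $\Bbbk$ is infinite. For an odd word $w$, transport this chart to $\Lambda_w$ by $g_wg_{\zeta_0}^{-1}\in\mathrm{SL}_2(\mathbb K)$.

For $\zeta'\ne-\zeta$, the turn $(\Lambda_{w\zeta},\Lambda_{w\zeta\zeta'})$ then has coordinates $\big(b(\zeta),c_\zeta(\zeta')\big)$ that do not depend on $w$. The maps $b$ and $c_\zeta$ are injective.

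**Definition 5.1.** A vertex $a$ of $Z$ is *good* if the following holds for every choice of $K$ distinct neighbors $a_i$ of $a$, and of a neighbor $a_i'\ne a$ of each $a_i$. With $\zeta_i=\zeta(a,a_i)$ and $\zeta_i'=\zeta(a_i,a_i')$, the set
$$\big\{(b(\zeta_i),c_{\zeta_i}(\zeta_i')):\ \zeta_i'\ne-\zeta_i\big\}$$
is generic. Otherwise $a$ is *bad*.

Put $R=\lfloor g(Z)/12\rfloor$. A *bad trail* is a nonbacktracking walk $a_0a_1\cdots a_{6(R-1)}$ in $Z$, together with a bad neighbor of each of $a_0,a_6,\dots,a_{6(R-1)}$.

**Lemma 5.2.** *If a labeling has no bad trail, then every $S\subset V(X)$ with $d|S|<(h+1)^{6r-3}$ satisfies $|\Gamma(S)|\ge(d-K)|S|$.*

*Proof.* Let $S_{\rm g}$ be the part of $S$ lying over good vertices. We claim that every nonempty $S'\subset S_{\rm g}$ contains a vertex that shares fewer than $K$ of its neighbors with the rest of $S'$.

Suppose not. Let $T'$ be the set of vertices with at least two neighbors in $S'$, and fix $t_0\in T'$. Consider all walks that start at $t_0$ and alternate between $T'$ and $S'$, and read off their label words.

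Let $\mathcal L$ consist of the lines $\Lambda_w$ for the odd words obtained. Let $\mathcal P$ consist of those points $\Lambda_w$, for the even words obtained, that lie on at least two lines of $\mathcal L$.

An odd walk ends in $S'$, over a good vertex. It can be continued through $K$ distinct vertices of $T'$, and from each of these to a different vertex of $S'$. By Definition 5.1, the resulting turns are generic. So $(\mathcal P,\mathcal L)$ is a rich family.

The image in $\mathcal G$ of an even word is determined by the endpoint of its walk. Theorem 4.1 therefore gives $(h+1)^{6r-3}\le|T'|\le d|S|$, a contradiction. This proves the claim.

Split $\Gamma(S)$ into $T_1$ and $T_2$, where $T_1$ is the part lying over neighbors of bad vertices. Let $E_i$ be the set of adjacent pairs in $S\times T_i$.

Every pair in $E_2$ has its first vertex in $S_{\rm g}$. By the claim, we can order $S_{\rm g}$ so that each vertex shares at most $K-1$ of its neighbors with later vertices. Charging each vertex of $T_2$ to its last neighbor gives
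$$|E_2|\le|T_2|+(K-1)|S|.$$

The pairs in $E_1$ form a forest on the disjoint union of $S$ and $T_1$. Indeed, a cycle would project to an infinite nonbacktracking walk in $Z$ on which every second vertex has a bad neighbor, and this would give a bad trail. Hence $|E_1|\le|T_1|+|S|$.

Adding the two bounds gives $d|S|\le|\Gamma(S)|+K|S|$. ∎

**Lemma 5.3.** *In a random labeling, the expected number of bad trails is $o(1)$.*

*Proof.* Let $\Omega$ be the set of all coordinates $(b(\zeta),c_\zeta(\zeta'))$, so that $|\Omega|=p(p+1)$. The polynomials in Definition 3.1 form a space of dimension $2D+2$. For each subset of $\Omega$ of size at most $2D+1$, fix a nonzero such polynomial vanishing on it. This gives a list of at most $p^{6D+3}$ polynomials.

The conditions imposed by a non-generic subset of $\Omega$ are spanned by at most $2D+1$ of them. So every non-generic subset lies in the zero set of a polynomial on the list.

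Fix a vertex $a$ and a polynomial $A+cB$ on the list. At most $D$ labels $\zeta$ are *exceptional*, meaning that $A$ and $B$ both vanish at $b(\zeta)$. For any other $\zeta$, the polynomial vanishes at $(b(\zeta),c_\zeta(\zeta'))$ for at most one $\zeta'$.

Say that a neighbor $a_1$ of $a$ is *caught* if $\zeta=\zeta(a,a_1)$ is exceptional, or if some edge from $a_1$ to a vertex other than $a$ is labeled $-\zeta$ or that one $\zeta'$. This has probability at most $(D+2d)/p\le3d/p$. The events for different neighbors are independent, because they involve disjoint sets of edges.

If $a$ is bad, then some polynomial on the list catches $K$ neighbors. Therefore
$$\Pr[a\text{ is bad}]\le p^{6D+3}\binom dK\Big(\frac{3d}p\Big)^K\le p^{6D+3}\big(9d^{-\eta}\big)^K\le2^{-K}.$$
The last step holds for large $d$, since $D\log p=o(K)$ as $d\to\infty$.

There are at most $md^{7R}$ candidates for a bad trail. The walk in a candidate is shorter than $g(Z)/2$, so it is a geodesic. Its $R$ chosen neighbors are thus at pairwise distance at least $4$, and they are bad independently. For large $m$ we have $m\le d^{19R}$. The expected number of bad trails is then at most $(d^{26}2^{-K})^R=o(1)$. ∎

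### 5.3 Spectral expansion

Let $\pi$ be the right regular representation of $\mathcal G$ on functions of mean zero, and write $\pi(a,a')=\pi\big(\overline{\zeta(a,a')}\big)$. The spectrum of $X$ consists of the spectrum of $Z$ together with that of the operator
$$(A_\pi F)(a)=\sum_{a'\sim a}\pi(a,a')F(a').$$
The corresponding nonbacktracking operator acts on functions on directed edges by
$$(B_\pi\Phi)(a,a')=\sum_{a''\sim a',\ a''\ne a}\pi(a',a'')\,\Phi(a',a'').$$

**Lemma 5.4.** *If $B_\pi$ has spectral radius at most $\sqrt{d-1}+\epsilon$, then $\lambda(X)\le2\sqrt{d-1}+\epsilon$.*

*Proof.* Suppose $A_\pi F=\mu F$ with $F\ne0$ and $|\mu|>2\sqrt{d-1}$. Write $\mu=\nu+(d-1)/\nu$ with $\nu$ real and $|\nu|>\sqrt{d-1}$. Put
$$\Phi(a,a')=\nu F(a')-\pi(a',a)F(a).$$
Substitution gives $B_\pi\Phi=\nu\Phi$. Taking $a'$ with $\|F(a')\|$ maximal shows that $\Phi\ne0$. Hence $|\mu|\le|\nu|+\sqrt{d-1}\le2\sqrt{d-1}+\epsilon$. ∎

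**Lemma 5.5.** *Fix a constant $C$ and let $\ell=\lceil C\log n\rceil$. For a random labeling and large $n$,*
$$\mathbb E\,\|B_\pi^\ell\|_{\rm F}^2\le n^2(d-1)^\ell .$$

*Proof.* Expanding the squared Frobenius norm gives a sum of traces over closed walks in $Z$. Each walk consists of two nonbacktracking walks of length $\ell$, and it occurs at most $d$ times.

Suppose such a walk uses $k$ distinct edges, of which $k_1$ are traversed exactly once. Then $2k-k_1\le2\ell$. Averaging over the label of an edge traversed once replaces one unitary factor by the mean of the generators. By Theorem 2.1, this mean has norm at most
$$\frac{2\sqrt p}{p+1}\le\frac1{\sqrt{d-1}} .$$
The expected trace of the walk is therefore at most $|\mathcal G|(d-1)^{-k_1/2}\le|\mathcal G|(d-1)^{\ell-k}$ in absolute value.

It remains to count the walks with $k$ distinct edges. Cut the walk into $J=O(1)$ nonbacktracking segments, each shorter than $g(Z)/2$. Call a step *stale* if its edge was traversed earlier, and *fresh* otherwise.

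The union of any two segments is a forest, so their common edges form a subpath. Hence the stale steps form at most $J^2$ intervals, each within one segment. Encode the walk by:

- its starting vertex;
- the positions of the stale intervals;
- the endpoint of each stale interval, given as an earlier position in the walk;
- the choice made at each fresh step.

By the girth condition, a stale interval is determined by its two endpoints. A fresh step has at most $d-1$ choices, or $d$ if it begins a segment. So there are at most $m\,\ell^{O(1)}(d-1)^k$ such walks.

Summing over $k$ bounds the expectation by $n\,\ell^{O(1)}(d-1)^\ell$. ∎

### 5.4 Proof of Theorem 1.1

Choose $C$ so that $\ell=\lceil C\log n\rceil$ satisfies $(2n^2)^{1/(2\ell)}\sqrt{d-1}\le\sqrt{d-1}+\epsilon$. Consider the potential
$$\Psi=\frac{\|B_\pi^\ell\|_{\rm F}^2}{2n^2(d-1)^\ell}+\#\{\text{bad trails}\}.$$
By Lemmas 5.3 and 5.5, $\mathbb E\Psi<1$ for large $n$.

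The potential is a sum of $\mathrm{poly}(n)$ terms, indexed by closed walks and by candidate trails. Each term is computable in polynomial time and depends on $O(\log n)$ labels from a fixed finite alphabet. All conditional expectations of $\Psi$ can therefore be computed in polynomial time by enumeration. Fixing the labels one at a time, we find a labeling with $\Psi<1$.

For this labeling, $B_\pi$ has spectral radius at most $\sqrt{d-1}+\epsilon$, so Lemma 5.4 gives part 1. Part 2 was proved in Section 5.1.

The labeling also has no bad trail. Since $h+1\ge d^{1-3\eta}$, $|\mathcal G|\le p^{6r}\le d^{6r(1+3\eta)}$ and $n\le|\mathcal G|^{1+\eta}$, we have
$$(h+1)^{6r}\ \ge\ n^{\frac{1-3\eta}{(1+3\eta)(1+\eta)}}\ \ge\ n^{1-7\eta}.$$
For large $n$, every set with $|S|\le n^{1-8\eta}=n^{1-\delta}$ thus satisfies $d|S|<(h+1)^{6r-3}$. Lemma 5.2 gives part 3. ∎

**Remark 5.6.** The method cannot reach linear size as it stands. The degree $\Delta$ must stay below the number $K$ of shared neighbors, while the group has about $p^{6r}$ elements. Theorem 4.1 therefore loses a factor of roughly $p/K$ in each of $6r$ dimensions.
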